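\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Link}{\mathrm{Join}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Un}{\mathrm{Un}}
\newcommand{\capa}{\mathrm{Cap}}
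\newcommand{\caph}{\mathrm{Cap}^{\mathrm{hom}}}
\newcommand{\negl}{O(n^{-\infty})}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\begin{document}

\title[Sharpness and disconnection on percolation clusters]{Sharp phase transition and quenched disconnection for the Gaussian free field on supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level sets of the Gaussian free field on the infinite cluster of supercritical Bernoulli bond percolation on $\bbZ^d$, $d\geq3$, possibly equipped with i.i.d.\ uniformly elliptic conductances. We prove that their phase transition is sharp: they are strongly non-percolative at every level above the critical level $h_*$, and strongly percolative at every level below it. We deduce that for $h<h_*$ and almost every environment, the probability that the level set above $h$ disconnects the blow-up of a regular compact set $A$ from the boundary of an enclosing box is $\exp\{-(\frac12(h_*-h)^2\caph(A)+o(1))N^{d-2}\}$. The proof of sharpness uses neither translation invariance of the quenched law nor positive association of the annealed law.
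\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns level-set percolation of the Gaussian free field (GFF) on the infinite cluster of supercritical bond percolation on $\bbZ^d$, $d\geq3$. We show that the phase transition of the level sets is sharp on both sides of the critical level. We then use this to determine the exact quenched cost of disconnecting a macroscopic body by the level set.

On $\bbZ^d$ with constant conductances, Sznitman~\cite{Sz15} obtained upper and lower large deviation bounds for the disconnection of a box. Nitzschner~\cite{N18} extended them to general sets by means of the solidification estimates of~\cite{NS20}. The two bounds involve two auxiliary critical levels, which delimit a strongly percolative and a strongly non-percolative regime. They match because these levels coincide, by a theorem of Duminil-Copin, Goswami, Rodriguez and Severo~\cite{DGRS}.

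Much less is known in a random environment. For uniformly elliptic ergodic conductances, Chiarini and Nitzschner~\cite{CN21} proved the analogous two bounds and left open whether the auxiliary levels agree. Chiarini, Liu and Nitzschner~\cite{CLN25} proved solidification estimates on percolation clusters, with disconnection by level sets as the intended application, and showed in~\cite{CLN26} that the critical level on Bernoulli clusters is deterministic and finite. To our knowledge, neither sharpness nor matching disconnection bounds were known for any non-constant i.i.d.\ environment. The obstacle is that the quenched law is positively associated but has no symmetry, while the annealed law is symmetric but is not known to be positively associated. The proof in~\cite{DGRS} needs both properties, and so do the proofs of supercritical sharpness for Bernoulli percolation in~\cite{GM90,DERST}. Muirhead's proof of subcritical sharpness~\cite{Mu24} dispenses with positive association, but it concerns stationary Gaussian fields, and the annealed field is not Gaussian.

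\medskip

Let us describe the set-up. Fix $d\geq 3$ and $\lambda_{\min}\in(0,1]$. Under a measure $\bbQ$, the edges of $\bbZ^d$ carry
\begin{equation}\label{eq:env}
\text{i.i.d.\ conductances }\omega_e\in\{0\}\cup[\lambda_{\min},1],\qquad\text{with }\bbQ[\omega_e>0]>p_c(\bbZ^d).
\end{equation}
This covers the whole supercritical phase of Bernoulli bond percolation ($\lambda_{\min}=1$), as well as i.i.d.\ uniformly elliptic conductances. Let $\cS_\infty$ be the infinite cluster of edges with positive conductance. \emph{Paths} only use such edges. Put $\cL f(x)=\sum_y\omega_{\{x,y\}}(f(y)-f(x))$ and let $g^\omega=(-\cL)^{-1}$ be the Green function on $\cS_\infty$. Under the quenched law $\bbP^\omega$, the GFF $\varphi$ is the centered Gaussian field on $\cS_\infty$ with covariance $g^\omega$. We write $\bbP$ for the annealed law, and set
\[
E^{\geq h}=\{x\in\cS_\infty:\varphi_x\geq h\},\qquad h_*^\omega=\inf\{h:\bbP^\omega[E^{\geq h}\text{ has an infinite cluster}]=0\}.
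\]
Let $B_n$ and $\partial B_n$ be the sup-norm ball and sphere of radius $n$ around the origin, and introduce the events
\begin{align*}
\Ex(n,h)&=\{E^{\geq h}\cap B_n\text{ contains a path of diameter at least }n/5\},\\
\Un(n,h,h')&=\Big\{\begin{array}{c}\text{any two paths in }E^{\geq h}\cap B_{2n}\text{ of diameter at least }n/10\\ \text{are connected in }E^{\geq h'}\cap B_{4n}\end{array}\Big\}.
\end{align*}

\begin{theorem}[$d\geq3$, \eqref{eq:env}]\label{thm:sharp}
There is $h_*\in[0,\infty)$ such that $h_*^\omega=h_*$ for $\bbQ$-a.e.\ $\omega$ and, for all $n\geq1$,
\begin{align}
\bbP[B_n\lr\partial B_{2n}\text{ in }E^{\geq h}]&\leq Ce^{-n^c}&&\text{if }h>h_*,\label{eq:sub}\\
\bbP[\Ex(n,h)\cap\Un(n,h,h')]&\geq1-Ce^{-n^c}&&\text{if }h'<h<h_*.\label{eq:super}
\end{align}
The constants $c,C>0$ depend on the levels.
\end{theorem}

By Markov's inequality and the Borel--Cantelli lemma, these bounds have quenched versions. For $\bbQ$-a.e.\ $\omega$, every $\rho\geq1$ and all large $n$, they hold under $\bbP^\omega$ (with a smaller $c$) for all translates of the events by $x\in B_{n^\rho}$. Estimates of this kind define the strongly non-percolative and strongly percolative regimes. Thus Theorem~\ref{thm:sharp} gives, for i.i.d.\ environments, the equality of the critical levels left open in~\cite{CN21}, and it does so without ellipticity.

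We turn to disconnection. Let $A\subseteq(-1,1)^d$ be compact, $A_N=(NA)\cap\bbZ^d$, and
\[
\cD_N^h=\{\text{no path in }E^{\geq h}\text{ joins }A_N\text{ to }\partial B_N\}.
\]
At large distances, $g^\omega(x,y)$ is equivalent to $\bar g(x-y)=\bar c\,|x-y|_2^{2-d}$ for a deterministic $\bar c>0$, see~\eqref{eq:green}. We denote by $\caph$ the capacity attached to this kernel. That is, for compact $F$, $1/\caph(F)$ is the infimum of $\iint\bar g(x-y)\,\nu(dx)\nu(dy)$ over probability measures $\nu$ on $F$, and the capacity of an open set is the supremum over its compact subsets.

\begin{theorem}[$d\geq3$, \eqref{eq:env}]\label{thm:disc}
Let $h<h_*$ and assume that $\caph(A)=\caph(\mathring A)$. For $\bbQ$-a.e.\ $\omega$,
\begin{equation}\label{eq:disc}
\lim_{N\to\infty}\frac1{N^{d-2}}\log\bbP^\omega[\cD_N^h]=-\frac12(h_*-h)^2\,\caph(A).
\end{equation}
For general compact $A$, the asymptotic lower bound holds with $\caph(A)$ and the asymptotic upper bound holds with $\caph(\mathring A)$.
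\end{theorem}

Most of the work goes into Theorem~\ref{thm:sharp}, and we now outline its proof. We write $\varphi=\eta+\sigma\xi$, where $\xi$ is an independent i.i.d.\ Gaussian field. Given $(\omega,\eta)$, the level set is an inhomogeneous Bernoulli percolation, so Harris' inequality applies. Under $\bbP$, it is a symmetric and almost local function of i.i.d.\ marks, so these marks can be resampled. The proof alternates between the two descriptions. Let $h_{**}$ be the level below which annuli are crossed with probability bounded away from zero.

First, we show that below $h_{**}$ two nearby long paths can be joined by opening few sites. The cost of doing so is much smaller than the cost of an environment in which this is impossible. Second, we prove that two small boxes at distance $n$ are connected, within distance $n^{1+o(1)}$, with probability at least $n^{-o(1)}$. If this failed, a long cluster would touch many distinct clusters, and repeated sprinkling would make its volume exceed the space available. This is the central step. It implies that either the level set is strongly percolative, or annuli of aspect ratio only $n^{o(1)}$ are blocked with probability $n^{-o(1)}$.

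Third, in the second case these annuli are thin enough to be assembled into cheap blocking surfaces, again outside an extremely unlikely set of environments. Finally, once we can both join and separate, we can reduce the range of dependence at scale $n$ to a power of $\log\log n$. An influence inequality for the truncated model then excludes the second case.

The last step adapts the interpolation between truncated fields from~\cite{DGRS}. Elsewhere we use ideas of Chayes~\cite{Ch91}, Cerf~\cite{Ce15}, and Benjamini and Tassion~\cite{BT17}, which are indicated where they appear. The proof of Theorem~\ref{thm:disc} follows the strategy of~\cite{Sz15,NS20,N18,CN21}. The Green function asymptotics of Dario and Gu~\cite{DG21} allow us to apply solidification directly in the continuum.

\medskip

The article is organized as follows. Section~\ref{sec:notation} contains notation and the local approximation of the field. The joining estimates are proved in Section~\ref{sec:join}. In Section~\ref{sec:criterion} we prove the two-point bound and a finite-size criterion for local uniqueness. The proof of Theorem~\ref{thm:sharp} is completed in Section~\ref{sec:equality}, and Theorem~\ref{thm:disc} is proved in Section~\ref{sec:disc}. Appendix~\ref{sec:renorm} contains a standard renormalization argument.

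The letters $c,C$ stand for positive constants that may change from line to line, while numbered constants are fixed. They may depend on $d$ and on the law of $\omega_e$. Unnumbered constants may also depend on the fixed levels and exponents under consideration. Levels always range over a fixed compact interval.

\section{Notation and local approximation of the field}\label{sec:notation}

\subsection{Notation and facts about the cluster}
We write $|\cdot|$ for the sup-norm, and distances and diameters refer to it. We let $B(x,R)=x+B_R$ and $\partial B(x,R)=\{y\in\bbZ^d:|y-x|=\lfloor R\rfloor\}$. A quantity is \emph{negligible in $n$}, written $\negl$, if it is $O(n^{-k})$ for every $k$.

We use the following classical bounds, see~\cite[Chapter 8]{Gr99} and~\cite{AP96}. For $n\geq1$ and $|x-y|\leq n$,
\begin{equation}\label{eq:perc}
\begin{gathered}
\bbQ[0\text{ lies in a finite cluster of diameter at least }n]+\bbQ[B_n\cap\cS_\infty=\varnothing]\leq Ce^{-cn},\\
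\bbQ[x,y\in\cS_\infty,\text{ and no path of length at most }Cn\text{ joins them}]\leq Ce^{-cn}.
\end{gathered}
\end{equation}
By~\cite[Theorems 1 and 2]{DG21}, there are random variables $\cT_y\geq1$ with $\bbQ[\cT_y\geq t]\leq Ce^{-t^c}$ such that, for $x,y\in\cS_\infty$,
\begin{align}
e^{t\cL}(y,y)&\leq Ct^{-d/2}&&\text{if }t\geq\cT_y,\label{eq:heat}\\
|g^\omega(x,y)/\bar g(x-y)-1|&\leq C|x-y|^{-1/2}&&\text{if }|x-y|\geq\cT_y.\label{eq:green}
\end{align}

\subsection{Local approximation}
Let $\sigma^2=1/(4d)$ and $\Pi=\mathrm{Id}+\sigma^2\cL$. This is a symmetric stochastic matrix with spectrum in $[0,1]$. Take independent standard Gaussian variables $W^m_x,\widetilde W^m_x,\widetilde W^m_e$, indexed by $m\geq0$, sites $x$ and edges $e$. With $\omega_x=\sum_{e\ni x}\omega_e$, the field
\[
\widehat W^m_x=\big(1-\tfrac{\omega_x}{2d}\big)^{1/2}\,\widetilde W^m_x+\sigma\sum_{e\ni x}\omega_e^{1/2}\,\widetilde W_e^m
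\]
has covariance $\Pi$. As $\sigma^2\sum_m\Pi^{2m}(\mathrm{Id}+\Pi)=g^\omega$, we may realize the GFF on $\cS_\infty$ as
\begin{equation}\label{eq:series}
\varphi=\sigma\sum_{m\geq0}\Pi^m(W^m+\widehat W^m)=\eta+\sigma\xi,\qquad\text{where }\xi=W^0.
\end{equation}
Outside $\cS_\infty$ we set $\eta=0$ and $\varphi=\sigma\xi$. Until the end of Section~\ref{sec:equality}, and in the appendix, we include these sites in $E^{\geq h}$ when $\varphi_x\geq h$. By~\eqref{eq:perc}, this changes the probabilities in Theorem~\ref{thm:sharp} by exponentially small amounts.

Assign each edge $\{x,x+e_i\}$ to $x$, and let $U_x$ collect the conductances and the Gaussian variables assigned to $x$, except $\xi_x$. We call the i.i.d.\ pairs $(U_x,\xi_x)$ the \emph{marks}. For $r\geq2$, define $\eta^r_x$ like $\eta_x$, keeping only the terms $m\leq r/2$ in~\eqref{eq:series}, if a path joins $x$ to $\partial B(x,r/2)$. Otherwise put $\eta^r_x=0$. Then $\eta_x^r$ is a function of $(U_y)_{y\in B(x,r)}$. The joint law of $\omega,\xi,\eta$ and the $\eta^r$ is invariant under all symmetries of $\bbZ^d$.

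\begin{lemma}\label{lem:approx}
There is $c_0\in(0,\frac18]$ such that for $r\geq2$,
\[
\bbP[|\eta_0-\eta^r_0|>r^{-c_0}]+\bbP[|\eta_0|>r]\leq Ce^{-r^{c_0}},\qquad\bbE[(\eta_0^r)^2]\leq Cr.
\]
\end{lemma}

\begin{proof}
By the spectral theorem, $\Pi^k(0,0)\leq e^{k\sigma^2\cL}(0,0)$. If $0\in\cS_\infty$ and $\cT_0\leq\sigma^2r$, then by~\eqref{eq:heat} the quenched variances of $\eta_0-\eta_0^r$ and $\eta_0$ are at most $Cr^{-1/2}$ and $Cr$. If $0\notin\cS_\infty$, both variables vanish outside an event of probability $Ce^{-cr}$. The first claim follows from the Gaussian tail bound, and the second from $\Pi^k(0,0)\leq1$.
\end{proof}

A \emph{field of range $r$} is a field $\zeta=(1-t)\eta^{r/2}+t\eta^r$ with $t\in[0,1]$. Given such a field (or $\zeta=\eta$) and a level $h$, a site $x$ is \emph{open} if $\zeta_x+\sigma\xi_x\geq h$, and \emph{closed} otherwise. We write $S\lr T$ if a path of open sites joins $S$ to $T$. We write $\bbP_h$ to indicate the level, and $P_h$ for the conditional law given $U=(U_x)_x$. Under $P_h$ the sites are open independently, with probabilities $p_x=\Phi((\zeta_x-h)/\sigma)$, where $\Phi$ is the standard Gaussian distribution function. In particular $P_h$ satisfies Harris' inequality. For an increasing event $\cA$ depending on finitely many sites, we have
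\begin{equation}\label{eq:russo}
I_x:=\frac{\partial P_h[\cA]}{\partial\zeta_x}=\frac1\sigma\Phi'\Big(\frac{\zeta_x-h}\sigma\Big)P_h[x\text{ is pivotal for }\cA],\qquad-\partial_hP_h[\cA]=\sum_xI_x.
\end{equation}

\subsection{Resampling and influences}\label{subsec:resample}
Let $\zeta$ have range $r$. Call a random finite set $\cK$ \emph{explorable} if each event $\{\cK=\cK_0\}$ is determined by the marks within distance $r+1$ of $\cK_0$. An example is the union of a fixed finite set with its open cluster inside a box. Take an independent \emph{copy} of all marks. The \emph{hybrid} configuration uses the original marks within distance $r+1$ of $\cK$, and the copy elsewhere. Decomposing according to the value of $\cK$ shows that the hybrid has the same law as the original configuration and the same set $\cK$. It agrees with the copy at distance more than $2r+1$ from $\cK$.

We use two inequalities for an event $\cA$ that depends on finitely many i.i.d.\ marks. Let $\cA^x$ be the event obtained after resampling the mark at $x$. If a randomized algorithm determines $\cA$ and reveals each mark with probability at most $\delta$, then by~\cite{OSSS} (see~\cite{DRT19} for general product spaces),
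\begin{equation}\label{eq:osss}
\bbP[\cA]\,\bbP[\cA^c]\leq\delta\sum_x\bbP[\cA\,\triangle\,\cA^x].
\end{equation}
Let $\mathrm{Inf}_x$ be the probability that the conditional probability of $\cA$, given all marks except the one at $x$, lies in $(0,1)$. By~\cite{BKKKL}, in the form proved in~\cite{GJN16} for arbitrary product spaces,
\begin{equation}\label{eq:bkkkl}
\sum_x\mathrm{Inf}_x\geq c\,\bbP[\cA]\,\bbP[\cA^c]\,\log\big(1/\max_x\mathrm{Inf}_x\big).
\end{equation}
Neither inequality requires monotonicity in the marks.

\section{Joining paths at a small cost}\label{sec:join}

We define
\[
h_{**}=\inf\{h:\liminf_n\bbP[B_n\lr\partial B_{2n}\text{ in }E^{\geq h}]=0\},
\]
so that
\begin{equation}\label{eq:cross}
\inf_{n\geq1}\bbP[B_n\lr\partial B_{2n}\text{ in }E^{\geq h}]>0\qquad\text{for }h<h_{**}.
\end{equation}
This is the only information on the phase of the model that is used in this section.

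\subsection{Paths with few closed sites}
The first lemma is a version of Chayes' theorem~\cite{Ch91} that critical first-passage times grow more slowly than any power.

\begin{lemma}\label{lem:few}
There is $C_1=C_1(d)$ such that for $h<h_{**}$ and $\vartheta\in(0,1)$, the following holds outside an event of probability negligible in $\ell$. One has $|\eta|\leq\ell^\vartheta$ on $B_{C_1\ell}$, and any two sites of $\cS_\infty\cap B_\ell$ are joined by a path in $B_{C_1\ell}$ with at most $\ell^\vartheta$ sites outside $E^{\geq h}$.
\end{lemma}

\begin{proof}
The bound on $\eta$ follows from Lemma~\ref{lem:approx}. Let $r=\ell^\delta$ with $\delta=\vartheta/(2d+4)$. We work with the field $\eta^r$ at a level in $(h,h_{**})$. By Lemma~\ref{lem:approx}, the bound~\eqref{eq:cross} holds for this model at all scales up to $2\ell$. Give passage time $0$ to the edges of $\bbZ^d$ with positive conductance and two open endpoints, and passage time $1$ to all other edges.

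Suppose that two subsets $S,T$ of a box $\Lambda$ are connected in $\Lambda$ with probability at least $q$. We claim that
\begin{equation}\label{eq:retry}
\bbP[\text{the passage time from $S$ to $T$ in $\Lambda$ exceeds }4drk]\leq(1-q)^k,\qquad k\geq 1.
\end{equation}
Indeed, the set $S_j$ of sites reached from $S$ within time $4drj$ is explorable. With probability at least $q$, the copy contains an open path from $S$ to $T$. After its last visit to the $(2r+1)$-neighborhood of $S_j$, this path is open in the hybrid. Hence, given $S_j$, the set $S_{j+1}$ meets $T$ with probability at least $q$. This proves~\eqref{eq:retry}.

Let $s\in[r^2,2\ell]$ and $k\in[0,s]$ be integers. By~\eqref{eq:cross} and symmetry, with probability at least $c$ an open path in $B_{2s}$ contains two sites $u,u'$ with $u_1'-u_1=k$. We apply the pigeonhole principle to $u$ and $u'-u$ at resolution $s/r$. This gives $w\in B_{4s}$ with $w_1=k$ and
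\[
\bbP[B(0,2s/r)\lr B(w,2s/r)\text{ in }B_{5s}]\geq cr^{-2d}.
\]
By~\eqref{eq:retry}, the passage time between these two boxes is at most $Cr^{2d+2}$ outside a negligible event. We may assume that this holds for all $s$ and $k$, and for all images of the two boxes under lattice symmetries that map $0$ into $B_{C_1\ell}$.

The sum of $w$ and its reflection $(w_1,-w_2,\dots,-w_d)$ is $2ke_1$. So if $|x-y|\leq s$, then $2d$ steps of the above kind lead from $x$ to within distance $1$ of $y$. They leave $2d+1$ gaps of size at most $5s/r$. We treat the gaps in the same way. After at most $2/\delta$ iterations all gaps are smaller than $r^2$. Thus any $x,y\in B_\ell$ are joined by a lattice path of passage time $t\leq Cr^{2d+2}$, which stays in $B_{C_1\ell/2}$ if $C_1(d)$ is large.

Now let $x,y\in\cS_\infty$. Keep the maximal pieces of this lattice path that have passage time $0$ and diameter at least $r$. Outside a negligible event, they lie in $\cS_\infty\cap E^{\geq h}$. A gap between two consecutive pieces (or between a piece and $x$ or $y$) with passage time $m$ has diameter at most $(m+1)(r+1)$. By~\eqref{eq:perc}, we may assume that it can be bridged by a path of length at most $C(m+1)r$. The bridges have total length at most $C(t+1)r\leq\ell^\vartheta$.
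\end{proof}

\subsection{Avoiding bad regions}
We need the failure of such a construction to be much less likely than the opening of the closed sites it produces. The next lemma achieves this by choosing a route at random. For a large scale $L$, set
\begin{equation}\label{eq:KD}
\beta=c_0/10,\qquad K=L^\beta,\qquad D=K^{1-\frac1{2d}},\qquad D'=K^{1-\frac2{3d}}.
\end{equation}
Thus $\log L\ll D'\ll D\ll K$. A field $\zeta$ of range $r$ is \emph{$L$-admissible} if $(\log L)^{2/c_0}\leq r\leq\sqrt L$. By Lemma~\ref{lem:approx}, for every $\varepsilon>0$ we then have $|\zeta-\eta|\leq\varepsilon$ on $B_{L^2}$ outside an event of probability negligible in $L$.

Tile $[-20L,20L]^d$ by closed cubes of side $\ell_j=2^{-j}L$, called the cubes of generation $j$, for $j_0\leq j\leq j_1$. Here $j_0$ is a constant with $2^{j_0}\geq100C_1$, and $j_1=\lceil\log_2(K\log L)\rceil$. Note that $\ell_j\geq\sqrt L$.

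\begin{lemma}\label{lem:route}
Suppose that each cube of generation $j$ is declared \emph{bad} on an event of probability negligible in $L$, determined by the marks within distance $C\ell_j$ of the cube. Otherwise it is \emph{good}. For large $L$, the following holds with probability at least $1-\frac12e^{-K}$.

Let $\Gamma\subseteq[-20L,20L]^d$ be any auxiliary random set. Assume that $\Gamma$ meets each given cube of generation $j$ with probability at most $C2^{-j}$, and never meets more than $C2^{j(d-1)}$ such cubes. Then some realization of $\Gamma$ is covered by at most $C'K^{1-1/d}$ good cubes, each of which meets $\Gamma$.
\end{lemma}

\begin{proof}
A generation has at most $L^d$ cubes. If more than $K$ of them are bad, then $cK$ of the bad ones depend on disjoint sets of marks. By a union bound, this has probability at most $e^{-2K}$. So we may assume that every generation has at most $K$ bad cubes.

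The expected number of bad cubes of generation $j$ that meet $\Gamma$ is then at most $C\min(K2^{-j},2^{j(d-1)})$. This is at most $C/\log L$ for $j=j_1$, and the sum over $j$ is at most $CK^{1-1/d}$. Hence some realization of $\Gamma$ meets no bad cube of generation $j_1$, and at most $CK^{1-1/d}$ bad cubes in total. Start from the cubes of generation $j_0$ that meet $\Gamma$, and repeatedly replace each bad cube by those of its $2^d$ children that meet $\Gamma$.
\end{proof}

Call a path \emph{long} if its diameter is at least $L/10$. It need not be open. The \emph{cost} of a path is the sum of $\log L+\zeta_x^2$ over its closed sites $x$. We define
\[
\Link(z,L)=\left\{\begin{array}{c}\text{every box $B(y,L)\subseteq B(z,10L)$ contains a long path, and any two long}\\ \text{paths in $B(z,10L)$ are joined in $B(z,11L)$ by a path of cost at most $D'$}\end{array}\right\}.
\]
This event becomes larger when the level decreases.

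\begin{proposition}\label{prop:join}
Let $h<h_{**}$. For large $L$ and every $L$-admissible field, $\bbP_h[\Link(z,L)^c]\leq e^{-K}$.
\end{proposition}

\begin{proof}
Take $z=0$. The first condition fails with probability at most $Ce^{-cL}$, by~\eqref{eq:perc}. Call a site $x$ \emph{big} if a path joins it to $\partial B(x,\sqrt L)$. Declare a cube $Q$ of generation $j$ good if it contains a big site, and any two big sites of the concentric cube $3Q$ are joined within distance $3C_1\ell_j$ of $Q$ by a path of cost at most $K^{1/(4d)}$. By~\eqref{eq:perc}, and by Lemma~\ref{lem:few} at a level in $(h,h_{**})$ with a small $\vartheta$, Lemma~\ref{lem:route} applies.

Let $\gamma,\gamma'$ be long paths in $B_{10L}$. Choose $L/10$ sites of $\gamma$ which all differ in some fixed coordinate, and let $x$ be uniform among them. Choose $x'\in\gamma'$ in the same way, and let $w$ be uniform in $[-10L,10L]^d$. Let $\Gamma$ be the union of the segments $[x,w]$ and $[w,x']$. If $Q$ has generation $j$ and $t\geq\ell_j$, then $x$ is within distance $t$ of $Q$ with probability at most $Ct/L$. Given $x$ at distance $t$ from $Q$, the segment $[x,w]$ meets $Q$ with probability at most $C(\ell_j/t)^{d-1}$. Since $d\geq3$, summation over dyadic $t$ shows that $\Gamma$ meets $Q$ with probability at most $C2^{-j}$.

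Lemma~\ref{lem:route} now gives a chain of at most $CK^{1-1/d}$ good cubes, each meeting the next, from a site of $\gamma$ to a site of $\gamma'$. Both sites are big. Of two consecutive cubes $Q,Q'$, the smaller one lies in $3Q\cap3Q'$ and contains a big site. Concatenation yields a path of cost at most $CK^{1-3/(4d)}\leq D'$.
\end{proof}

\subsection{Pivotal boxes}
A set is \emph{fat} if it is a union of boxes of radius $L$. We will often use the following observation.
\begin{equation}\label{eq:anchored}
\begin{minipage}{0.86\linewidth}
Consider the union of a fat set $S$ with some open paths that start in $S$. On $\Link(z,L)$, if this union meets $B(z,5L)$, then it contains a long path in $B(z,10L)$.
\end{minipage}
\end{equation}
Indeed, either $S$ contains a box of radius $L$ inside $B(z,8L)$, or one of the open paths runs from $B(z,5L)$ to $\partial B(z,6L)$.

In what follows, $\cA=\{S\lr T\}$, where $S$ and $T$ are fat sets at distance at least $100L$, and $T$ has finite complement. Let $\bar S$ be the union of $S$ with all open paths that start in $S$, and define $\bar T$ in the same way. Let $\Piv(z,L)$ be the event that, after all sites of $B(z,L)$ are closed, $\cA$ fails and both $\bar S$ and $\bar T$ meet $B(z,L+1)$. This event increases with $L$ and depends only on the configuration outside $B(z,L)$. It occurs whenever a modification of the sites of $B(z,L)$ and of their incident edges changes the occurrence of $\cA$.

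The next lemma adapts an argument of Cerf~\cite{Ce15} to the measure $P_h$.

\begin{lemma}\label{lem:cerf}
For large $L$, if $P_h[\Link(z,L)]\geq\frac12$, then
\[
P_h[\Piv(z,4L)\cap\cA^c]\leq e^{D/2}\sum_{x\in B(z,11L)}I_x.
\]
\end{lemma}

\begin{proof}
Let $\gamma,\gamma'$ be long paths in $B(z,10L)$. A path of cost at most $D'$ has at most $D'/\log L$ closed sites. So there are at most $e^{CD'}$ choices for its endpoints together with its set $F$ of closed sites, and for each choice $\prod_{x\in F}p_x\geq e^{-CD'}$. Hence there are $u\in\gamma$ and $v\in\gamma'$ with
\begin{equation}\label{eq:uv}
P_h[u\lr v\text{ in }B(z,11L)]\geq e^{-CD'}.
\end{equation}
By~\eqref{eq:anchored}, whose proof only uses the first condition in $\Link(z,L)$, the event $\Piv(z,4L)\cap\cA^c$ implies that $u\in\bar S$ and $v\in\bar T$ for some pair satisfying~\eqref{eq:uv}. Fix such a pair.

Let $\cK$ be the set of sites joined to $S$ by an open path. Let $\partial\cK$ be the set of sites outside $\cK$ that lie in $S$ or are linked to $\cK$ by an edge of positive conductance. Condition on a value of $\cK$ for which $\cA$ fails, $u\in\bar S$ and $v\notin\cK$. The sites of $\partial\cK$ are closed, and the sites outside $\cK\cup\partial\cK$ keep their product law. Let $Z$ be the set of $x\in\partial\cK\cap B(z,11L)$ that are joined to $v$ by a path whose sites, apart from $x$, are open and outside $\cK\cup\partial\cK$. The case $x=v$ is allowed. Put $W=1\wedge\sum_{x\in Z}p_x$.

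In an unconditioned configuration, an open path from $v$ to $u$ in $B(z,11L)$ first enters $\cK\cup\partial\cK$ at an open site of $Z$. So~\eqref{eq:uv} gives $E_h[W\mid\cK]\geq e^{-CD'}$. By Harris' inequality,
\[
E_h[W;\,v\in\bar T\mid\cK]\geq e^{-CD'}P_h[v\in\bar T\mid\cK].
\]
If $v\in\bar T$, then every site of $Z$ is closed and pivotal for $\cA$. Since $\Phi(1-\Phi)\leq C\Phi'$, we obtain
\[
e^{-CD'}P_h[u\in\bar S,\,v\in\bar T,\,\cA^c]\leq\sum_{x\in B(z,11L)}p_x(1-p_x)P_h[x\text{ is pivotal}]\leq C\sum_{x\in B(z,11L)}I_x.
\]
It remains to sum over the at most $CL^{2d}$ pairs.
\end{proof}

\section{A finite-size criterion for local uniqueness}\label{sec:criterion}

Given a large integer $n$, we define $L=L_n$ through~\eqref{eq:KD} and the first of the relations
\begin{equation}\label{eq:scales}
K=(\log n)^{1+\frac1{2d}},\qquad D=(\log n)^{1-\frac1{4d^2}},\qquad\kappa=e^{-D},\qquad M=M_n=\exp\big\{(\log n)^{1-\frac1{9d^2}}\big\}.
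\end{equation}
The point of this choice is that $e^{-K}$ is negligible in $n$, while $\kappa=n^{-o(1)}$. In this section we use the field $\zeta=\eta^r$ with $r=\sqrt L$. For every $\varepsilon>0$ and $h<h_{**}$,
\begin{equation}\label{eq:typical}
\bbP_h\big[|\zeta_z-\eta_z|\leq\varepsilon\text{ and }\Link(z,L)\text{ occurs, for all }z\in B_{n^3}\big]\geq1-\negl.
\end{equation}

\subsection{A lower bound on the two-point function}

\begin{lemma}\label{lem:arm}
For $h<h_{**}$ and large $n$, $\bbP_h[B_L\lr\partial B_n]\geq\kappa^2$.
\end{lemma}

\begin{proof}
Suppose not. Let $\cA=\{B_L\lr\partial B_{n^2}\}$ and $\theta(t)=\bbP_t[\cA]$ for $t\in[h,h+\varepsilon]$, where $h+\varepsilon<h_{**}$. By~\eqref{eq:cross}, \eqref{eq:typical} and a union bound, $\theta\geq cn^{-2d}$ on this interval.

As in~\cite{DRT19}, determine $\cA$ by exploring the open clusters of $\partial B_k$, with $k$ uniform in $[n^2/2,n^2]$. The mark at $x$ is revealed only if $\partial B_k$ meets $B(x,n)$ or $B(x,L)\lr\partial B(x,n)$. This has probability at most $C/n+\kappa^2\leq2\kappa^2$. Moreover, $\bbP_t[\cA\,\triangle\,\cA^x]\leq2\,\bbP_t[\Piv(x,L)\cap\cA^c]$. By Proposition~\ref{prop:join} and Markov's inequality, the hypothesis of Lemma~\ref{lem:cerf} fails with negligible probability. So~\eqref{eq:osss} and~\eqref{eq:russo} give
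\[
\theta/2\leq2\kappa^2e^D(-\theta')+\negl.
\]
Thus $-(\log\theta)'\geq e^D/5$ on $[h,h+\varepsilon]$. As $e^D\gg\log n$, this contradicts $\theta\geq cn^{-2d}$.
\end{proof}

We now lower the level in \emph{stages}. Given $h_0<h_{**}$, let $h_j=h_0-j(\log n)^{-2}$, where $j$ will be at most $C\log n$. Given $U$, the open sets at the levels $h_j$ form an increasing Markov chain. We generate it with independent uniform variables $V^j_x$, one for each stage and site. At stage $j$, the mark at $x$ is $(U_x,V_x^0,\dots,V_x^j)$, and the resampling of Subsection~\ref{subsec:resample} applies to these marks. Given all of them, each closed site $x$ opens at the next stage independently, with probability at least $c(\log n)^{-2}e^{-C\zeta_x^2}$. Since $\log L\geq\log\log n$, a path of cost at most $D'$ becomes open with probability at least $e^{-CD'}\geq\kappa$. Therefore:
\begin{equation}\label{eq:sprinkle}
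\begin{minipage}{0.86\linewidth}
If $\Link(z,L)$ occurs at stage $j$, then two given sets, each containing a long path in $B(z,10L)$, are connected in $B(z,11L)$ at stage $j+1$ with conditional probability at least $\kappa$.
\end{minipage}
\end{equation}
The combination of resampling and~\eqref{eq:sprinkle} replaces the FKG inequality. We set
\[
J=\big\lceil(D^{-1}\log n)^{1/2}\big\rceil,\qquad\mu=\big\lceil e^{20dJD}\big\rceil.
\]
Then $\log\mu\leq C(\log n)^{1-1/(8d^2)}$, so that $\mu=M^{o(1)}$.

\begin{proposition}\label{prop:twopoint}
Let $h<h_{**}$, let $n$ be large and let $s\in[\sqrt n,n]$ be an integer. If $|x-y|\leq s$, then with $\bbP_h$-probability at least $\mu^{-C}$, the boxes $B(x,L)$ and $B(y,L)$ intersect or are connected in $B(x,\mu s)$.
\end{proposition}

\begin{proof}
Fix $h_0\in(h,h_{**})$. Let $\cK_j(x)$ be the union of $B(x,L)$ with its open cluster in $B(x,5^js)$ at stage $j$. Let $\cC_j(x)$ be the $L$-neighborhood of $\cK_j(x)$, and put $\tau_j(w)=\bbP[w\in\cC_j(0)]$. This function increases with $j$ and is invariant under the lattice symmetries that fix $0$. It suffices to show that $\tau_{J+3d}\geq\mu^{-C}$ on $B_s$. We disregard the negligible event on which~\eqref{eq:typical} fails at some stage. Let $\mathcal R$ be the event that $\cK_0(0)$ meets each of the hyperplanes $\{w_1=k\}$, $0\leq k\leq s$. By Lemma~\ref{lem:arm} and symmetry, $\bbP[\mathcal R]\geq\kappa^2/(2d)$.

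\smallskip
\emph{Step 1: Gluing.} Form the hybrid at stage $j$ for the explorable set $\cK_j(0)$, and use primes for the copy. We claim that, given both configurations,
\begin{equation}\label{eq:attach}
\begin{minipage}{0.86\linewidth}
if $x\in\cC_j(0)$ and $y\in\cC'_j(x)$, then $y\in\cC_{j+1}(0)$ in the hybrid with conditional probability at least $\kappa$.
\end{minipage}
\end{equation}
If $B(y,L)$ is within distance $3L$ of $\cK_j(0)$, this follows from~\eqref{eq:anchored} and~\eqref{eq:sprinkle}. Otherwise the copy contains an open path from $B(y,L)$ to $B(x,L)$. Stop it at its first site $z$ within distance $3L$ of $\cK_j(0)$. The stopped path is open in the hybrid, and we apply~\eqref{eq:anchored} and~\eqref{eq:sprinkle} at $z$. It follows from~\eqref{eq:attach} that for every set $V$,
\begin{equation}\label{eq:glue}
\tau_{j+1}(y)\geq\kappa\,\bbP[\cC_j(0)\cap V\neq\varnothing]\,\min_{x\in V}\tau_j(y-x)-\negl.
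\end{equation}
In particular, $\tau_{j+1}(x+w)\geq\kappa\,\tau_j(x)\tau_j(w)-\negl$. A direct application of~\eqref{eq:anchored} and~\eqref{eq:sprinkle} also gives
\begin{equation}\label{eq:overlap}
\bbP[\cC_j(x)\cap\cC_j(x')\neq\varnothing]\leq\kappa^{-1}\tau_{j+1}(x'-x)+\negl.
\end{equation}

\smallskip
\emph{Step 2: Volume growth.} Call an integer $k$ \emph{cheap} if $\tau_J(w)\geq\mu^{-2}$ for some $w$ with $w_1=k$. We claim that among any $\mu$ distinct integers in $[0,s]$, two have a cheap difference. Suppose that $k_1,\dots,k_\mu$ is a counterexample. We show by induction that
\begin{equation}\label{eq:growth}
\bbP\big[|\cC_j(0)|\geq\mu^{j/2}\big]\geq q_j:=\kappa^{4j},\qquad0\leq j\leq J.
\end{equation}
This is clear for $j=0$. Assume it for some $j<J$. On $\mathcal R$, choose $x_1,\dots,x_\mu\in\cC_j(0)$ with first coordinates $k_1,\dots,k_\mu$. Let $X$ be the number of indices $i$ such that $\cC_j'(x_i)$ has at least $\mu^{j/2}$ sites and is disjoint from all the other sets $\cC'_j(x_{i'})$. By~\eqref{eq:overlap}, the conditional mean of $X$ is at least $\mu(q_j-2/(\kappa\mu))\geq\mu q_j/2$. Since $X\leq\mu$, we have $X\geq\mu q_j/4$ with conditional probability at least $q_j/4$.

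By~\eqref{eq:attach}, with conditional probability at least $\kappa/2$, a fraction $\kappa/2$ of the sites of $\bigcup_i\cC'_j(x_i)$ belongs to $\cC_{j+1}(0)$. Altogether,
\[
\bbP\big[|\cC_{j+1}(0)|\geq\tfrac18\kappa q_j\,\mu^{1+j/2}\big]\geq\frac{\kappa^3q_j}{16d}-\negl\geq q_{j+1}.
\]
As $\kappa q_j/8\geq\mu^{-1/2}$, this proves~\eqref{eq:growth}. But $\mu^{J/2}\geq n^{10d}$, while $|\cC_J(0)|\leq n^{2d}$. This contradiction proves the claim.

\smallskip
\emph{Step 3: From many points to all points.} Adding a vector to its reflection and using~\eqref{eq:glue}, we see that $\tau_{J+1}(2ke_i)\geq\mu^{-C}$ for every cheap $k$ and every $i$. Let $H$ be a maximal subset of $\{0,\dots,s\}$ in which no two distinct elements have a cheap difference. Then $|H|<\mu$, and every integer in $[0,s]$ differs from an element of $H$ by a cheap number. Put $Y=(2H+\{0,1\}-s)^d$. By~\eqref{eq:glue}, for a suitable $C$ the sets
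\[
V_y=\{w\in B_s:\tau_{J+d}(y-w)\geq\mu^{-C}\},\qquad y\in Y,
\]
cover $B_s$.

Call $y\in Y$ \emph{popular} if $\cC_0(0)$ meets $V_y$ with probability at least $\kappa^2/(4d|Y|)$. By~\eqref{eq:glue}, a popular $y$ satisfies $\tau_{J+d+1}(y)\geq\mu^{-C}$, and hence $\tau_{J+d+2}\geq\mu^{-C}$ on all of $V_y$. With positive probability, $\mathcal R$ occurs and $\cC_0(0)$ meets no $V_y$ with $y$ unpopular. Therefore \emph{every} hyperplane $\{w_1=k\}$, $0\leq k\leq s$, contains a site $w$ with $\tau_{J+d+2}(w)\geq\mu^{-C}$. By reflection, $\tau_{J+d+3}(2ke_i)\geq\mu^{-C}$ for all $|k|\leq s$. Every $w\in B_s$ is the sum of $d$ such vectors and an element of $\{0,1\}^d$, on which $\tau_0=1$. So $d$ more applications of~\eqref{eq:glue} finish the proof.
\end{proof}

\subsection{Merging the crossing clusters}
We introduce
\begin{equation}\label{eq:htilde}
u_n(h)=\bbP[B_{n/M_n}\nlr\partial B_{10n}\text{ in }E^{\geq h}],\qquad\widetilde h=\sup\{h:\liminf_nM_n^d\,u_n(h)=0\}.
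\end{equation}
Let $\mathcal U(n,h,h')$ be the event that all paths in $E^{\geq h}\cap B_{4n}$ from $B_{2n}$ to $\partial B_{4n}$ are connected in $E^{\geq h'}\cap B_{4n}$. The following proof uses the halving scheme of Benjamini and Tassion~\cite{BT17}, which also appears in~\cite{DGRS}. What matters later is that the aspect ratio $M$ is only $n^{o(1)}$.

\begin{proposition}\label{prop:unique}
For $h'<h<h_{**}$, one has $\bbP[\mathcal U(n,h,h')^c]\leq CM^du_n(h)+\negl$.
\end{proposition}

\begin{proof}
Fix $h_0\in(h',h)$. Put $s=\lfloor n/M\rfloor$, $\rho=5\mu s$, $J_1=\lceil d\log_2(9n)\rceil$ and $t_j=3n-jn/J_1$. All clusters are taken in $B_{4n}$. Let $\mathcal H$ be the event that every site of $B_{3n}$ is within distance $2s$ of the cluster of $\partial B_{4n}$ at stage $0$. By~\eqref{eq:typical} and a union bound, $\bbP[\mathcal H^c]\leq CM^du_n(h)+\negl$.

A cluster at stage $j$ is \emph{counted} if it contains a path from $B_{t_j}$ to $\partial B_{4n}$ that is open at stage $0$. Let $N_j$ be the number of counted clusters. We claim that on $\mathcal H$, outside a negligible event,
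\begin{equation}\label{eq:halve}
N_{j+1}\leq\max(1,N_j/2),\qquad0\leq j<J_1.
\end{equation}
Then $N_{J_1}\leq1$, and the proposition follows from~\eqref{eq:typical}.

Let $\cK$ be the union of $\partial B_{4n}$, its cluster at stage $0$, and the counted clusters at stage $j$. This set is explorable, and inside $B_{t_j}$ it consists of counted clusters only. We condition on the marks near $\cK$, which determine $\mathcal H$, and form the hybrid. Call a counted cluster \emph{deep} if it contains a path from $B_{t_{j+1}}$ to $\partial B_{4n}$ that is open at stage $0$. If at most one cluster is deep, then $N_{j+1}\leq1$. Otherwise it suffices to show that each deep cluster $\cK^1$ is connected at stage $j+1$ to the union $\cK^2$ of the other counted clusters, outside a negligible event.

Let $t_{j+1}\leq t\leq t_j-3\rho$. The sphere $\partial B_t$ is connected in $\bbZ^d$ and meets both $\cK^1$ and $\cK^2$. On $\mathcal H$, each of its sites is within distance $2s$ of $\cK^1\cup\cK^2$. So there are $x\in\cK^1$ and $y\in\cK^2$ within distance $2s$ of this sphere with $|x-y|\leq5s$. By Proposition~\ref{prop:twopoint}, with probability at least $\mu^{-C}$ the boxes $B(x,L)$ and $B(y,L)$ intersect or are joined by an open path of the copy inside $B(x,\rho)$. In the second case, consider the last site of the path within distance $L$ of $\cK^1$, and from there on the first site within distance $L$ of $\cK^2$. The portion strictly between these sites is open in the hybrid. Thus either $\cK^1$ and $\cK^2$ meet a common box of radius $5L$, or an open path of diameter at least $2L$ runs from distance $L+1$ of $\cK^1$ to distance $L+1$ of $\cK^2$. Applying~\eqref{eq:sprinkle} once or twice, we connect $\cK^1$ to $\cK^2$ with conditional probability at least $\kappa^2$.

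We can choose $M^{1/2}$ values of $t$ that are $10\rho$ apart. The corresponding attempts use disjoint sets of variables. They all fail with probability at most $(1-\kappa^2\mu^{-C})^{M^{1/2}}+\negl$, which is negligible. A union bound over $\cK^1$ and $j$ proves~\eqref{eq:halve}.
\end{proof}

A standard renormalization turns these finite-size statements into stretched exponential bounds. The proof of the next proposition is given in Appendix~\ref{sec:renorm}.

\begin{proposition}\label{prop:renorm}
One has $h_{**}<\infty$. The bound~\eqref{eq:sub} holds for $h>h_{**}$, and the bound~\eqref{eq:super} holds for $h'<h<\min(\widetilde h,h_{**})$.
\end{proposition}

\section{Equality of the critical levels}\label{sec:equality}

The aim of this section is the following statement.

\begin{proposition}\label{prop:equal}
$\widetilde h\geq h_{**}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
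By Propositions~\ref{prop:renorm} and~\ref{prop:equal}, the bounds~\eqref{eq:sub} and~\eqref{eq:super} hold with $h_*:=h_{**}$. For $h>h_*$, \eqref{eq:sub} excludes an infinite cluster. For $h'<h<h_*$, the events in~\eqref{eq:super} almost surely occur for $n=2^k$ and all large $k$. The paths given by $\Ex(2^k,h)$ are then linked into an infinite cluster of $E^{\geq h'}$. Hence $h_*^\omega=h_*$ almost surely. Finally, $h^\omega_*\geq0$ on every transient weighted graph, see~\cite{BLM87} and~\cite[Proposition A.2]{AS18}.
\end{proof}

We prove Proposition~\ref{prop:equal} by contradiction, and fix for the rest of the section
\[
\widetilde h<a<b<h_{**}.
\]
For every $h>\widetilde h$ we have $u_n(h)\geq cM_n^{-d}$ for all large $n$.

\subsection{Separating at a small cost}
We first turn this annealed bound into a bound on $P_h$ that holds with high probability. We use the entropy method (see~\cite[Chapter 6]{BLM13}), with the fluctuations in $U$ controlled by the derivative in the level.

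\begin{lemma}\label{lem:cut}
Let $\widetilde h<h<h_{**}$ and $\vartheta>0$. For the field $\eta$, outside an event of probability negligible in $\ell$, one has $P_h[B_\ell\nlr\partial B_{2\ell}]\geq\exp(-\ell^\vartheta)$.
\end{lemma}

\begin{proof}
Let $n=\lfloor\ell/20\rfloor$. We use the scales~\eqref{eq:scales} and the field $\zeta$ of Section~\ref{sec:criterion}. Choose $\widetilde h<h_0<h_0+\varepsilon<h$ and an arbitrary constant $k$. Put $\cA=\{B_{n/M}\lr\partial B_{10n}\}$ and, for $t\in[h_0,h_0+\varepsilon]$,
\[
Y(t)=-\log P_t[\cA^c],\qquad\lambda_0=\tfrac\varepsilon2e^{-D},\qquad y_0=\frac{k\log n}{\lambda_0},\qquad Z=Y\wedge y_0.
\]
We will show that
\begin{equation}\label{eq:Ytail}
\bbP[Y(h_0+\varepsilon)\geq y_0]\leq CM^dn^{-k}.
\end{equation}
This suffices. Indeed, $B_\ell$ is covered by $CM^d$ translates of $B_{n/M}$, and $CM^dy_0\leq\ell^\vartheta$. So the lemma follows from~\eqref{eq:Ytail}, Harris' inequality and~\eqref{eq:typical}, because $k$ is arbitrary.

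Call $U$ \emph{regular} if $|\zeta_z|\leq L$ and $P_h[\Link(z,L)]\geq\frac12$ for all $z\in B_{20n}$. This fails with negligible probability. A superscript $x$ indicates that $U_x$ has been resampled. Put $\pi_x=P_t[\Piv(x,L)\mid\cA^c]$. On $\cA^c\setminus\Piv(x,L)$, the event $\cA$ still fails after resampling. So $Y^x-Y\leq-\log(1-\pi_x)$. If $U^x$ is regular, closing all of $B(x,L)$ also shows that $Y^x-Y\leq L^{d+3}$. Hence, if $U$ and $U^x$ are regular,
\[
(Z^x-Z)_+\leq L^{d+3}\min(1,2\pi_x)\,1_{\{Y<y_0\}}.
\]
For regular $U$, Lemma~\ref{lem:cerf} gives $\sum_x\pi_x\leq CL^de^{D/2}(-\partial_tY)$.

Let $|\lambda|\leq\lambda_0$, so that $e^{|\lambda|Z}\leq n^k$ and $|\lambda|L^{d+3}\leq1$. By the tensorization of entropy and Jensen's inequality, for large $n$,
\begin{align*}
\mathrm{Ent}(e^{\lambda Z})&\leq\sum_x\bbE\big[\lambda(Z^x-Z)(e^{\lambda Z^x}-e^{\lambda Z});\,Z^x>Z\big]\\
&\leq\lambda^2e^D\,\bbE[-e^{\lambda Z}\partial_tZ]+\lambda^2\,\bbE[e^{\lambda Z}].
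\end{align*}
The last term absorbs the contribution of irregular $U$ or $U^x$. Put $\Psi(\lambda,t)=\lambda^{-1}\log\bbE[e^{\lambda Z(t)}]$, extended by continuity to $\lambda=0$. The inequality above reads $\partial_\lambda\Psi+e^D\partial_t\Psi\leq1$. We integrate it along the segment from $(-\lambda_0,h_0)$ to $(\lambda_0,h_0+\varepsilon)$ and obtain
\[
\bbE\big[e^{\lambda_0Z(h_0+\varepsilon)}\big]\leq\frac{e^{2\lambda_0^2}}{\bbE[e^{-\lambda_0Z(h_0)}]}\leq\frac2{\bbE[e^{-Y(h_0)}]}=\frac2{\bbP_{h_0}[\cA^c]}\leq CM^d.
\]
Markov's inequality now gives~\eqref{eq:Ytail}.
\end{proof}

We return to a general scale $L$, with $K$ and $D$ as in~\eqref{eq:KD}, and define
\[
\Sep(z,L)=\big\{P_h[B(z,L)\nlr\partial B(z,3L)]\geq e^{-D/2}\big\}.
\]

\begin{proposition}\label{prop:sep}
For $h\geq a$, large $L$ and every $L$-admissible field, $\bbP[\Sep(z,L)^c]\leq e^{-K}$.
\end{proposition}

\begin{proof}
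By monotonicity we may take $h=a$, and we take $z=0$. Let $z_Q$ be a site closest to the center of a cube $Q$ of generation $j$. Declare $Q$ good if $P_a[B(z_Q,\ell_j)\nlr\partial B(z_Q,2\ell_j)]\geq\exp(-K^{1/(4d)})$. By Lemma~\ref{lem:cut} at a level in $(\widetilde h,a)$, Lemma~\ref{lem:route} applies. Let $\Gamma$ be the boundary of $[-t,t]^d$, where $t$ is a uniform integer in $[3L/2,2L]$. Some realization of $\Gamma$ is covered by $CK^{1-1/d}$ good cubes. A path from $B_L$ to $\partial B_{3L}$ crosses the annulus around one of them. By Harris' inequality, all these annuli are blocked with $P_a$-probability at least $\exp(-CK^{1-3/(4d)})\geq e^{-D/2}$.
\end{proof}

Together, the joining and separating estimates compare pivotal boxes with pivotal sites.

\begin{lemma}\label{lem:piv}
Let $h\in[a,b]$, let $L$ be large, let the field be $L$-admissible, and let $\cA=\{S\lr T\}$ be as in Lemma~\ref{lem:cerf}. Then
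\begin{align}
\bbP_h[\Piv(z,L)]&\leq e^{D/2}\,\bbP_h[\Piv(z,4L)\cap\cA^c]+e^{-K},\label{eq:piv1}\\
\bbP_h[\Piv(z,L)]&\leq e^D\sum_{x\in B(z,11L)}\bbE[I_x]+3e^{-K}\,\bbP_h[\Piv(z,15L)].\label{eq:piv2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the decreasing event that no open path from $S$ to $T$ avoids $B(z,L)$. Then $\Piv(z,L)\subseteq\Piv(z,4L)\cap\mathcal N$, and $\mathcal N\cap\{B(z,L)\nlr\partial B(z,3L)\}\subseteq\cA^c$. Condition on the sites outside $B(z,4L)$ and apply Harris' inequality. On $\Sep(z,L)$, this gives
\[
P_h[\Piv(z,L)]\leq e^{D/2}P_h[\Piv(z,4L)\cap\cA^c],
\]
and~\eqref{eq:piv1} follows. If in addition $P_h[\Link(z,L)]\geq\frac12$, we apply Lemma~\ref{lem:cerf}. The event that one of these two conditions fails has probability at most $3e^{-K}$. It depends only on the marks in $B(z,12L)$, so it is independent of $\Piv(z,15L)\supseteq\Piv(z,L)$. This proves~\eqref{eq:piv2}.
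\end{proof}

\subsection{Reducing the range of dependence}
Let $n$ be large, and let $L_n$ and $M$ be as in~\eqref{eq:scales}. We consider the events
\begin{equation}\label{eq:events}
\cA=\{B_s\lr\partial B_m\},\qquad\frac n{3M}\leq s\leq\frac nM,\qquad10n\leq m\leq20n.
\end{equation}
Let $\zeta$ be a field of range $r$ with $(\log\log n)^{3/c_0}\leq r\leq\sqrt{L_n}$. It is $L$-admissible for all $L\in[r^2,15L_n]$. Write $F(L)=\sum_z\bbP_h[\Piv(z,L)]$. By~\eqref{eq:piv2} and~\eqref{eq:russo},
\[
F(L)\leq CL^de^{D}\,(-\partial_h\bbP_h[\cA])+3e^{-K}F(15L).
\]
We iterate this inequality from $L=r^2$ up to the first scale that is at least $L_n$. The remainder is then negligible in $n$. Since $D\ll K$, the factor $3e^{-K}$ gained at one scale outweighs the factor $CL^de^D$ at the next. We obtain
\begin{equation}\label{eq:F}
\sum_z\bbP_h[\Piv(z,r^2)]\leq\exp(r^{2\beta})\,(-\partial_h\bbP_h[\cA])+\negl,\qquad h\in[a,b].
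\end{equation}

Let $r_*$ be the smallest number of the form $2^{-k}\sqrt{L_n}$ that is at least $(\log\log n)^{3/c_0}$. We write $\bbP^*_h$ for probabilities that refer to the field $\eta^{r_*}$.

\begin{lemma}\label{lem:interp}
Let $\varepsilon>0$. For $h\in[a+\varepsilon,b-\varepsilon]$ and $\cA$ as in~\eqref{eq:events},
\[
\bbP[\cA\text{ occurs in }E^{\geq h+\varepsilon}]-\negl\leq\bbP^*_h[\cA]\leq\bbP[\cA\text{ occurs in }E^{\geq h-\varepsilon}]+\negl.
\]
\end{lemma}

\begin{proof}
Let $2r_*\leq r\leq\sqrt{L_n}$ and $\Delta=\eta^r-\eta^{r/2}$. Let $\theta(t,h)$ be the probability of $\cA$ for the field $\eta^{r/2}+t\Delta$. Then $\partial_t\theta=\sum_x\bbE[\Delta_xI_x]$. We have $I_x\leq CP_h[\Piv(x,r^2)]$, and the right-hand side is independent of $\Delta_x$. Therefore
\[
|\partial_t\theta|\leq3r^{-c_0}(-\partial_h\theta)+C\,\bbE\big[|\Delta_0|;\,|\Delta_0|>3r^{-c_0}\big]\sum_x\bbP_h[\Piv(x,r^2)].
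\]
By Lemma~\ref{lem:approx} and the Cauchy--Schwarz inequality, the expectation is at most $C\exp(-r^{c_0}/4)$. Since $2\beta=c_0/5$, \eqref{eq:F} yields
\[
|\partial_t\theta|\leq4r^{-c_0}(-\partial_h\theta)+\negl,\qquad h\in[a,b].
\]
Integration along segments shows that, up to negligible errors, $\theta(0,h)$ lies between $\theta(1,h+4r^{-c_0})$ and $\theta(1,h-4r^{-c_0})$. We apply this for $r=2r_*,4r_*,\dots,\sqrt{L_n}$. The total shift of the level is at most $Cr_*^{-c_0}$, which tends to $0$. We conclude with~\eqref{eq:typical}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:equal}}
Let $G$ be the middle third of $[a,b]$, and let $\rho=\lfloor\sqrt n\rfloor$. For $0\leq k\leq n^{1/3}+1$, let $\cA_k$ be the event~\eqref{eq:events} with $s=\lfloor n/(2M)\rfloor+3k\rho$ and $m=20n-3k\rho$. These events increase with $k$. Hence we can fix $k\leq n^{1/3}$ such that
\begin{equation}\label{eq:boundary}
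\int_G\bbP_h^*[\cA_{k+1}\setminus\cA_k]\,dh\leq Cn^{-1/3}.
\end{equation}
Put $\cA=\cA_k$, $S=B_s$, $T=\{x:|x|\geq m\}$ and $\theta(h)=\bbP_h^*[\cA]$. The event $\cA$ fails in $E^{\geq a}$ with probability at least $u_n(a)\geq cM^{-d}$. By~\eqref{eq:cross} and a union bound, it occurs in $E^{\geq b}$ with probability at least $cM^{-d}$. So Lemma~\ref{lem:interp} gives
\begin{equation}\label{eq:twosided}
cM^{-d}\leq\theta(h)\leq1-cM^{-d},\qquad h\in G.
\end{equation}

We next show that all influences are small at most levels. Let $\mathrm{Arm}_h(x)$ be the event that two distinct open clusters of $B(x,\rho)\setminus\{x\}$ contain a neighbor of $x$ and meet $\partial B(x,\rho)$. With $\zeta=\eta^{r_*}$, put
\[
\pi(h)=\bbE\big[\sigma^{-1}\Phi'((\zeta_0-h)/\sigma);\,\mathrm{Arm}_h(0)\big].
\]
If $x$ is at distance more than $\rho$ from $S\cup T$, then $\bbE[I_x]\leq\pi(h)$. Since $\mathrm{Arm}_h(x)$ does not depend on $\xi_x$, the integral $\int\pi(h)\,dh$ is the probability that $\mathrm{Arm}_h(x)$ occurs at the level $h=\zeta_x+\sigma\xi_x$ at which $x$ opens.

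To bound this probability, open the sites of $B_{\rho/2}$ one at a time by lowering the level. If $x\in B_{\rho/4}$ has the above property, then its opening unites two clusters of $B_{\rho/2}$ with at least $\rho/5$ sites each. Such a union lowers the number of clusters of that size. This number increases at most $5|B_{\rho/2}|/\rho$ times, because each increase uses $\rho/5$ sites that did not lie in such a cluster before. By translation invariance,
\begin{equation}\label{eq:twoarm}
\int\pi(h)\,dh\leq C/\rho.
\end{equation}

Now apply Lemma~\ref{lem:piv} with $L=L_n$. If $z$ is within distance $2\rho$ of $S\cup T$, then $\Piv(z,4L_n)\cap\cA^c\subseteq\cA_{k+1}\setminus\cA_k$, and we use~\eqref{eq:piv1}. Otherwise we use~\eqref{eq:piv2}. This gives
\[
\max_z\bbP^*_h[\Piv(z,L_n)]\leq n^{o(1)}\big(\bbP_h^*[\cA_{k+1}\setminus\cA_k]+\pi(h)\big)+\negl.
\]
By~\eqref{eq:boundary} and~\eqref{eq:twoarm}, the left-hand side is at most $n^{-1/4}$ for all $h$ in a set $G'\subseteq G$ of measure at least $|G|/2$.

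The influence of the mark at $z$ satisfies $\mathrm{Inf}_z\leq\bbP_h^*[\Piv(z,r_*^2)]\leq\bbP_h^*[\Piv(z,L_n)]$. So~\eqref{eq:bkkkl} and~\eqref{eq:F} show that for $h\in G'$,
\[
c\,\theta(1-\theta)\log n\leq\exp(r_*^{2\beta})(-\theta')+\negl.
\]
Here $r_*^{2\beta}\leq C(\log\log n)^{3/5}$, so that $\exp(r_*^{2\beta})=(\log n)^{o(1)}$. By~\eqref{eq:twosided}, the error term can be absorbed. Thus $\log\frac\theta{1-\theta}$ decreases by at least $(\log n)^{1-o(1)}$ over $G$. On the other hand, \eqref{eq:twosided} bounds this decrease by $C\log M=C(\log n)^{1-1/(9d^2)}$. For large $n$ this is a contradiction. \qed

\section{Quenched disconnection}\label{sec:disc}

In this section we prove Theorem~\ref{thm:disc}. Level sets are again subsets of $\cS_\infty$. By the Borel--Cantelli lemma, we may assume that $\max_{y\in B_{3N}}\cT_y=N^{o(1)}$. We also write $\bar g(t)=\bar c\,t^{2-d}$ for $t>0$.

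\subsection{Lower bound}
Let $F\subseteq(-1,1)^d$ be the closed $\delta$-neighborhood of $A$. Let $f_N$ and $\capa_N$ be the equilibrium potential and the capacity of $F_N\cap\cS_\infty$ in $\cS_\infty$. Recall that $1/\capa_N$ is the minimal $g^\omega$-energy of a probability measure on this set. Since $g^\omega(\cdot,y)$ is superharmonic, \eqref{eq:green} and the minimum principle give
\[
g^\omega(x,y)\geq(1-o(1))\,\bar g(|x-y|_2\vee\sqrt N),\qquad x,y\in B_N\cap\cS_\infty.
\]
Rescale the minimizing measures by $1/N$ and pass to a weak limit, which is supported on $F$. Lower semicontinuity of the energy gives $\limsup_NN^{2-d}\capa_N\leq\caph(F)$.

Let $\widetilde\bbP$ be the law of $\varphi-(h_*-h+\delta)f_N$ under $\bbP^\omega$. Its relative entropy with respect to $\bbP^\omega$ is $H_N=\frac12(h_*-h+\delta)^2\capa_N$. The shifted field satisfies $\cD_N^h$ unless $E^{\geq h_*+\delta}\cap B_N$ contains a path of diameter $\delta N/2$. By the quenched form of~\eqref{eq:sub}, $\widetilde\bbP[\cD_N^h]\to1$. The entropy inequality gives
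\[
\log\bbP^\omega[\cD_N^h]\geq\log\widetilde\bbP[\cD_N^h]-\frac{H_N+e^{-1}}{\widetilde\bbP[\cD_N^h]}.
\]
As $\caph(F)\downarrow\caph(A)$ when $\delta\downarrow0$, the lower bound follows.

\subsection{Upper bound}
We use the following consequence of~\cite[Corollary 3.4]{NS20}. Fix a compact set $A'\subseteq\bbR^d$ of positive capacity, and $\delta,\chi\in(0,1)$. Let $U_0$ be a bounded Borel set that contains the $\delta$-neighborhood of $A'$. Let $\Sigma$ be a compact set which Brownian motion, started at any point of $\partial U_0$, hits with probability at least $\chi$ before moving a distance $\epsilon$. Then, uniformly in $U_0$ and $\Sigma$,
\begin{equation}\label{eq:solid}
\caph(\Sigma)\geq(1-o(1))\,\caph(A')\qquad\text{as }\epsilon\to0.
\end{equation}

We may assume that $\mathring A\neq\varnothing$. Fix such a set $A'\subseteq\mathring A$ and levels $h<h_2<h_1<h_*$. Put
\[
R=\lfloor N^{1/(2d)}\rfloor,\qquad\varrho=R^{1/(4d)},\qquad\widehat L=N/\log N,\qquad\psi=\eta-\eta^R.
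\]
Under $\bbP^\omega$, the field $\psi$ on $\cS_\infty$ is centered Gaussian, and its covariance is a tail of the series $\sigma^2\sum_k\Pi^k=g^\omega$. On $B_{3N}$ this covariance is therefore at most $g^\omega$, and by~\eqref{eq:heat} it is at most $CR^{-1/2}\leq\bar g(\varrho)$. With~\eqref{eq:green}, we get
\begin{equation}\label{eq:cov}
\bbE^\omega[\psi_x\psi_y]\leq(1+o(1))\,g_\varrho(x,y),\qquad\text{where }g_\varrho(x,y)=\bar g(|x-y|_2\vee\varrho).
\end{equation}
Call a site $x\in\cS_\infty\cap B_{3N}$ \emph{low} if $\psi_x\leq-(h_2-h)$. Let $\Sigma\subseteq\bbR^d$ be the union of the closed Euclidean unit balls around the low sites.

\smallskip
\emph{Step 1: Coarse graining.} Call $x\in R\bbZ^d\cap B_{2N}$ \emph{irregular} if the translate by $x$ of $\Ex(R,h_1)\cap\Un(R,h_1,h_2)$ fails for the field $\varphi-\psi$. We apply~\eqref{eq:super} at slightly modified levels, Lemma~\ref{lem:approx} and the Borel--Cantelli lemma. They show that for $\bbQ$-a.e.\ $\omega$ and large $N$, each $x$ is irregular with $\bbP^\omega$-probability at most $e^{-R^c}$. These events are independent for sites at mutual distance more than $10R$. Hence the probability that there are at least $N^{d-2}$ irregular sites is at most $(CN^de^{-R^c})^{cN^{d-2}}$. This does not contribute at speed $N^{d-2}$. From now on we assume that $\cD_N^h$ occurs and that there are fewer irregular sites.

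Call $x\in R\bbZ^d$ \emph{blocked} if $x\in B_{2N}$ and either $x$ is irregular or $B(x,4R)$ contains a low site. Let $O$ be the set of sites joined to the complement of $B_{2N}$ by a nearest-neighbor path of unblocked sites of $R\bbZ^d$. Along such a path, the paths provided by the events $\Ex$ are connected to each other in $E^{\geq h}$. As $\cD_N^h$ occurs, $O$ contains no $x$ with $B(x,R)\subseteq A_N$.

For $y\in\bbR^d$, let $\alpha(y)$ be the proportion of $y+[-\widehat L,\widehat L]^d$ that is covered by the cells $x+[0,R)^d$, $x\in O$. This function is continuous. The set $U_0=\{\alpha<\frac12\}$ is bounded and contains the $cN$-neighborhood of $NA'$, and $\alpha=\frac12$ on $\partial U_0$.

\smallskip
\emph{Step 2: $\Sigma$ is a porous interface.} Let $y\in\partial U_0$. Among the sites of $R\bbZ^d$ in $y+[-\widehat L,\widehat L]^d$, the proportion that belongs to $O$ lies in $[\frac14,\frac34]$. Apply the Efron--Stein inequality to $1_O$ under the uniform measure on these sites. It shows that in some coordinate direction, at least $c(\widehat L/R)^{d-1}$ lines of sites meet both $O$ and its complement. Each such line contains a blocked site.

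Since $(\widehat L/R)^{d-1}\gg N^{d-2}$, most of these blocked sites have a low site within distance $4R$. We keep $m\geq c(\widehat L/R)^{d-1}$ such lines at mutual distance at least $10R$, and one low site for each. The uniform probability measure on the corresponding unit balls has $\bar g$-energy at most
\[
\frac Cm\Big(1+\sum_{1\leq k\leq C\widehat L/R}k^{d-2}(kR)^{2-d}\Big)\leq C\widehat L^{2-d}.
\]
Thus the part of $\Sigma$ within distance $2\widehat L$ of $y$ has capacity at least $c\widehat L^{d-2}$. Brownian motion from $y$ therefore hits $\Sigma$ before moving a distance $C\widehat L$ with probability at least $c$. After scaling by $1/N$, \eqref{eq:solid} gives $\caph(\Sigma)\geq(1-o(1))N^{d-2}\caph(A')$.

\smallskip
\emph{Step 3: A union bound.} Move the normalized equilibrium measure of $\Sigma$ to the centers of the unit balls. Since $\varrho\to\infty$, this gives a probability measure $\nu$ on the low sites whose $g_\varrho$-energy is at most $(1+o(1))/\caph(\Sigma)$. Draw $k=\lceil N^{d-2}\varrho^{-1/2}\rceil$ independent sites from $\nu$. The mean $g_\varrho$-energy of their empirical measure exceeds that of $\nu$ by at most $\bar g(\varrho)/k=o(N^{2-d})$. So there are low sites $x_1,\dots,x_k$ with
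\[
\frac1{k^2}\sum_{i,j}g_\varrho(x_i,x_j)\leq\frac{1+o(1)}{N^{d-2}\caph(A')},
\]
where the term $o(1)$ is deterministic. For a fixed sequence with this property, \eqref{eq:cov} and the Gaussian tail bound give
\[
\bbP^\omega\Big[\frac1k\sum_i\psi_{x_i}\leq-(h_2-h)\Big]\leq\exp\Big\{-(1-o(1))\frac{(h_2-h)^2}2N^{d-2}\caph(A')\Big\}.
\]
The number of sequences is at most $|B_{3N}|^k=\exp(o(N^{d-2}))$. Consequently
\[
\limsup_NN^{2-d}\log\bbP^\omega[\cD_N^h]\leq-\tfrac12(h_2-h)^2\caph(A').
\]
Letting $h_2\uparrow h_*$ and $A'\uparrow\mathring A$ along sequences completes the proof of Theorem~\ref{thm:disc}. \qed

\medskip
We end with some comments on the scope of the method.

\begin{remark}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \emph{(What is used about the field)} Apart from the inequality $h_*\geq0$, the proof of Theorem~\ref{thm:sharp} uses only~\eqref{eq:perc}, the independent Gaussian component $\sigma\xi$, the lattice symmetries, and the local approximations of Lemma~\ref{lem:approx}. It does not use the Markov property of the GFF or the sign of its correlations. For constant conductances, it gives another proof of the equality of critical levels in~\cite{DGRS}, with local uniqueness in the sprinkled form~\eqref{eq:super}.
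\item \emph{(What remains open)} We use the independence of the environment in an essential way, through the resampling of marks. Our results do not cover the general ergodic conductances of~\cite{CN21} or the strongly correlated clusters of~\cite{CLN25}. Nor do they cover the vacant set of random interlacements on $\cS_\infty$, which has no analogue of the component $\sigma\xi$.
\end{enumerate}
\end{remark}

\appendix
\section{Proof of Proposition~\ref{prop:renorm}}\label{sec:renorm}

We use a sprinkled renormalization in the spirit of~\cite{RS13}. Fix $\varepsilon>0$ and an integer $n_0$. Suppose that for $x\in n_0\bbZ^d$ and $t\in[0,\varepsilon]$, we are given a translation covariant notion of $x$ being \emph{$t$-bad}, determined by $\omega$ and the field in $B(x,10n_0)$. Assume that a $t$-bad site is still $(t+u)$-bad after the field is changed by at most $u$ in sup-norm. We claim that if $n_0\geq C(\varepsilon)$ and $\bbP[0\text{ is $\varepsilon$-bad}]\leq c_1$, for a small $c_1=c_1(d)$, then
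\begin{equation}\label{eq:badclusters}
\bbP[\text{some $*$-cluster of $0$-bad sites meets $B_{5n}$ and has diameter at least }n/100]\leq Ce^{-n^c}.
\end{equation}

Let $n_k=20^kn_0$ for $k\geq1$. Let $q_k(t)$ be the probability that a $*$-path of $t$-bad sites of $n_0\bbZ^d$ joins $B_{n_k}$ to the complement of $B_{2n_k}$. Such a path at scale $n_{k+1}$ crosses two annuli of scale $n_k$ whose centers are more than $10n_k$ apart, and there are at most $C(d)$ choices for the centers. We replace $\eta$ by $\eta^{n_k}$, which makes the two crossings independent, and then change back. By Lemma~\ref{lem:approx}, for large $n_0$ and some $C_2=C_2(d)$,
\[
q_{k+1}(t)\leq C_2\,q_k(t+2n_k^{-c_0})^2+\exp(-n_k^{c_0/2}).
\]
Put $t_k=\varepsilon-2\sum_{1\leq i<k}n_i^{-c_0}$, which is positive for large $n_0$, and $\gamma=\min(2,20^{c_0/2})$. A union bound gives $2C_2q_1(t_1)\leq e^{-\gamma}$ if $c_1$ is small. By induction, $2C_2q_k(t_k)\leq\exp(-\gamma^k)$ for all $k$. Another union bound gives~\eqref{eq:badclusters}.

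\smallskip
\emph{The subcritical bound.} Call $x$ $t$-bad if $B(x,n_0)\lr\partial B(x,2n_0)$ in $E^{\geq h-t}$. A long path in $E^{\geq h}$ produces a $*$-path of $0$-bad sites, so~\eqref{eq:badclusters} implies~\eqref{eq:sub}. If $h-\varepsilon>h_{**}$, the hypothesis of~\eqref{eq:badclusters} holds for some large $n_0$. For fixed $\varepsilon$ and $n_0$, it also holds when $h$ is large. This shows that $h_{**}<\infty$.

\smallskip
\emph{The supercritical bound.} Let $h'<h<\min(\widetilde h,h_{**})$. Choose $\varepsilon$ such that $h+\varepsilon<\min(\widetilde h,h_{**})$ and $h'+\varepsilon<h-\varepsilon$. Call $x$ $t$-good if $B(x,n_0)\lr\partial B(x,10n_0)$ in $E^{\geq h+t}$ and the translate by $x$ of $\mathcal U(n_0,h-t,h'+t)$ occurs. Otherwise call it $t$-bad. By Proposition~\ref{prop:unique},
\[
\bbP[0\text{ is $\varepsilon$-bad}]\leq CM_{n_0}^d\,u_{n_0}(h+\varepsilon)+O(n_0^{-\infty}).
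\]
By~\eqref{eq:htilde}, this is at most $c_1$ for some arbitrarily large $n_0$. So~\eqref{eq:badclusters} applies.

Let $n\gg n_0$, and suppose that the event in~\eqref{eq:badclusters} does not occur. The exterior $*$-boundary of a finite $*$-cluster of bad sites is connected~\cite{Ti13} and consists of good sites. We can therefore reroute any path of $n_0\bbZ^d$ around the bad clusters, provided its endpoints lie neither in one of them nor in one of their holes. Every $*$-connected set in $B_{2n+n_0}$ of diameter at least $n/20$ contains such a site. It follows that any two such sets are joined by a path of $0$-good sites in $B_{3n}$, and that $B_{n/2}$ contains a path of $0$-good sites of diameter at least $n/3$.

By the definition of a good site, the crossings in $E^{\geq h}$ attached to neighboring good sites are connected to each other in $E^{\geq h'}$. They are also connected to every path in $E^{\geq h}$ of diameter at least $10n_0$ that passes within distance $n_0$ of one of these sites. This gives $\Un(n,h,h')$ and $\Ex(n,h')$. Since $h'<h<\min(\widetilde h,h_{**})$ were arbitrary, \eqref{eq:super} follows. \qed

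\begin{thebibliography}{99}

\bibitem{AS18} A.~Ab\"acherli and A.-S.~Sznitman. Level-set percolation for the Gaussian free field on a transient tree. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54, 2018.

\bibitem{AP96} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24:1036--1048, 1996.

\bibitem{BT17} I.~Benjamini and V.~Tassion. Homogenization via sprinkling. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.

\bibitem{BLM13} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BKKKL} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson and N.~Linial. The influence of variables in product spaces. \emph{Israel J. Math.} 77:55--64, 1992.

\bibitem{BLM87} J.~Bricmont, J.~L.~Lebowitz and C.~Maes. Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Statist. Phys.} 48:1249--1268, 1987.

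\bibitem{Ce15} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43, 2015.

\bibitem{Ch91} L.~Chayes. On the critical behavior of the first passage time in $d\geq3$. \emph{Helv. Phys. Acta} 64, 1991.

\bibitem{CLN25} A.~Chiarini, Z.~Liu and M.~Nitzschner. Solidification estimates for random walks on supercritical percolation clusters. arXiv:2508.19929, 2025.

\bibitem{CLN26} A.~Chiarini, Z.~Liu and M.~Nitzschner. Phase transition for strongly correlated percolation models on supercritical Bernoulli clusters. arXiv:2609.08882, 2026.

\bibitem{CN21} A.~Chiarini and M.~Nitzschner. Disconnection and entropic repulsion for the harmonic crystal with random conductances. \emph{Comm. Math. Phys.} 386:1685--1745, 2021.

\bibitem{DG21} P.~Dario and C.~Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.} 49:556--636, 2021.

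\bibitem{DERST} S.~Diskin, P.~Easo, R.~Ramanan Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172:839--913, 2023.

\bibitem{DRT19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Exponential decay of connection probabilities for subcritical Voronoi percolation in $\bbR^d$. \emph{Probab. Theory Related Fields} 173, 2019.

\bibitem{Gr99} G.~R.~Grimmett. \emph{Percolation}. Second edition, Springer, 1999.

\bibitem{GJN16} G.~R.~Grimmett, S.~Janson and J.~R.~Norris. Influence in product spaces. \emph{Adv. in Appl. Probab.} 48(A), 2016.

\bibitem{GM90} G.~R.~Grimmett and J.~M.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430:439--457, 1990.

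\bibitem{Mu24} S.~Muirhead. Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. \emph{Ann. Probab.} 52:838--881, 2024.

\bibitem{N18} M.~Nitzschner. Disconnection by level sets of the discrete Gaussian free field and entropic repulsion. \emph{Electron. J. Probab.} 23, Paper No.~105, 2018.

\bibitem{NS20} M.~Nitzschner and A.-S.~Sznitman. Solidification of porous interfaces and disconnection. \emph{J. Eur. Math. Soc.} 22:2629--2672, 2020.

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~A.~Servedio. Every decision tree has an influential variable. In \emph{46th Annual IEEE Symposium on Foundations of Computer Science}, 2005.

\bibitem{RS13} P.-F.~Rodriguez and A.-S.~Sznitman. Phase transition and level-set percolation for the Gaussian free field. \emph{Comm. Math. Phys.} 320:571--601, 2013.

\bibitem{Sz15} A.-S.~Sznitman. Disconnection and level-set percolation for the Gaussian free field. \emph{J. Math. Soc. Japan} 67:1801--1843, 2015.

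\bibitem{Ti13} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.

\end{thebibliography}

\end{document}
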